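# INFINITELY MANY CRITICAL POINTS FOR A CLASS OF NONSYMMETRIC FUNCTIONALS WITH NEARLY CRITICAL GROWTH

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every smooth bounded domain $\Omega\subset\mathbb R^N$, $N\ge3$, there is $p_\Omega<2^*=2N/(N-2)$ with the following property. For each fixed $p\in(p_\Omega,2^*)$, the equation $-\Delta u=|u|^{p-2}u+\Lambda(x)$ has infinitely many solutions, for every Hölder continuous forcing term and every smooth boundary datum. This answers the question of Bahri and Lions at the upper end of the subcritical range. No symmetry, smallness or genericity is assumed.

## 1. Introduction

Let $\Omega$ be a bounded connected open subset of $\mathbb R^N$ ($N\ge3$) of class $C^{2,\alpha}$, and set $2^*=2N/(N-2)$. We look for critical points of

$$f(u)=\frac12\int_\Omega|\nabla u|^2-\int_\Omega G(x,u),\qquad u\in H^1_0(\Omega),$$

where $G$ grows like $|s|^p$ with $2<p<2^*$. For even $G$, the theory of Ambrosetti and Rabinowitz [1] gives infinitely many of them. Pellacci and Squassina [14] extended this theory to lower semicontinuous functionals with a general principal part $j(x,u,\nabla u)$. Without symmetry they obtain one nontrivial solution, and two solutions when a small forcing term is added.

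Whether symmetry is needed for infinite multiplicity is an old question, even for the Laplacian. Its model case is

$$(P_1)\qquad\begin{cases}-\Delta u=|u|^{p-2}u+\Lambda(x)&\text{in }\Omega,\\ u=u_0&\text{on }\partial\Omega.\end{cases}$$

For $u_0=0$, the conjecture of Bahri and Lions [5] predicts infinitely many solutions for every $\Lambda$ and every $p\in(2,2^*)$. Our first result is the following.

**Theorem 1.1.** *There exists $p_\Omega\in(2,2^*)$, depending only on $\Omega$, such that for every $p\in(p_\Omega,2^*)$, every $\Lambda\in C^{0,\alpha}(\overline\Omega)$ and every $u_0\in C^{2,\alpha}(\partial\Omega)$, problem $(P_1)$ has a sequence of classical solutions which is unbounded in $H^1(\Omega)$.*

The leading term need not be odd either. Writing $s_\pm=\max\{\pm s,0\}$, consider

$$(P_2)\qquad\begin{cases}-\Delta u=\gamma_+u_+^{p-1}-\gamma_-u_-^{p-1}+c(x)\arctan(u^2)&\text{in }\Omega,\\ u=0&\text{on }\partial\Omega.\end{cases}$$

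For $\gamma_\pm=1$ this is the nonsymmetric model nonlinearity of [14].

**Theorem 1.2.** *Let $p\in(p_\Omega,2^*)$, $\gamma_\pm>0$ and $c\in C^2(\overline\Omega)$. Then $(P_2)$ has a sequence of solutions $u_n$ with $f(u_n)\to+\infty$.*

Problem $(P_1)$ with $u_0=0$ was first treated, for a restricted range of exponents, by Bahri and Berestycki [4], Struwe [18] and Rabinowitz [16]. Bahri and Lions [5] and Tanaka [19] reached $p<(2N-2)/(N-2)$. For $u_0\neq0$, Bolle, Ghoussoub and Tehrani [7] obtained $p<2N/(N-1)$. These proofs compare $f$ with an even functional. They need the perturbation to be smaller than the gaps between the symmetric minimax levels, and this is the source of the bounds on $p$. In the whole subcritical range there are the results of Bahri [3] for generic $\Lambda$ and of Molle and Passaseo [13] for a cube. Constructions with a fixed number of bubbles, such as [15], give only finitely many solutions for each $p$ near $2^*$.

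The preprint [12] announces infinitely many solutions under the Ambrosetti–Rabinowitz hypotheses without oddness. We have not verified that result and do not use it. The hypotheses of [1] include $G_s(x,0)=0$, which fails for $(P_1)$.

To our knowledge, Theorem 1.1 is the first result beyond the exponent of [5] for arbitrary smooth domains and data. It does not settle the whole conjecture: it leaves open the exponents between $(2N-2)/(N-2)$ and $p_\Omega$, and data which are only in $L^2$.

Our solutions do not come from an even functional. After a dilation, they are close to $1$ in most of a very large domain and have a great number of thin negative spikes. The spikes behave like small charges which neutralize the source $u^{p-1}$. Since $p$ is fixed, every estimate must be uniform in their number.

We would like to minimize over the background $v$ and then maximize over the positions of the spikes. However, the energy is not convex in $v$. We make it convex by adding $\frac K2\int(v-h)^2$, where $h$ is an auxiliary function, and the main difficulty is to obtain $v=h$ exactly. To do so we maximize over $h$ as well, after subtracting a multiple of the squared defect in a local Pohozaev identity. We then prove that all the added terms vanish at a maximum point.

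Several ingredients have precedents. Maximization over the positions of many bumps was used by Cerami, Passaseo and Solimini [8]. The profile of a spike is that of the plasma problem [10]. The separation argument of Section 6 adapts an idea of Lieb for Coulomb gases (see [17]). The use of a squared defect is in the spirit of Fletcher's exact penalty functions [9].

Section 2 states the general result. Section 3 collects auxiliary facts, and Section 4 constructs the energy of one spike. Section 5 introduces the convex problem, and Section 6 describes its almost maximal configurations. Section 7 studies the Pohozaev defect. The theorems are proved in Section 8.

## 2. General setting and main result

Let $G\in C^2(\overline\Omega\times\mathbb R)$ and $g=G_s$. Assume that there are $\gamma_\pm>0$ such that, for every $S>0$,

$$t^{-p}G(x,ts)\longrightarrow\frac{\gamma_+s_+^p+\gamma_-s_-^p}{p}\quad\text{in }C^2(\overline\Omega\times[-S,S])\text{ as }t\to+\infty.\tag{2.1}$$

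**Theorem 2.1.** *There exists $p_\Omega\in(2,2^*)$, depending only on $\Omega$, such that if $p\in(p_\Omega,2^*)$ and (2.1) holds, then*

$$(P)\qquad-\Delta u=g(x,u)\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega$$

*has weak solutions $u_n\in H^1_0(\Omega)\cap L^\infty(\Omega)$ with $\|u_n\|_p\to\infty$ and $f(u_n)\to+\infty$.*

Replacing $u$ by a nonzero multiple, we may suppose that $\gamma_+=1\le\gamma_-=:\gamma$. Set

$$m=p-1,\qquad G_0(s)=\frac{s_+^p+\gamma s_-^p}{p},\qquad g_0=G_0'.$$

For large $R$, let $t=R^{2/(p-2)}$, $\Omega_R=R\Omega$ and $d(y)=\operatorname{dist}(y,\partial\Omega_R)$. Define

$$H(y,s)=\chi(s)\big[t^{-p}G(y/R,ts)-G_0(s)\big],\qquad g_R=g_0+H_s.$$

Here $\chi\in C_c^\infty(\mathbb R)$ equals $1$ on $[-3/\kappa,3/\kappa]$, with $\kappa=\kappa(p)$ given by Lemma 3.4. If

$$-\Delta u=g_R(y,u),\qquad u\in H^1_0(\Omega_R),\qquad |u|\le3/\kappa,\tag{2.2}$$

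then $t\,u(Rx)$ solves $(P)$. We will solve (2.2) for all large $R$.

**Remark 2.2 (order of the constants).** The symbols $c_N,C_N$ denote positive constants depending only on $N$. We will fix $A$ large, $\eta$ small and $K$ large, in this order and depending only on $N$. The constants $c,C$, and those implicit in $O(\cdot)$, depend only on $N$ and $\Omega$.

Next we take $\delta>0$ small in terms of these constants, then $p$ close to $2^*$, and finally $R$ large. We write $o(1)$ for quantities which tend to zero as $p\to2^*$, uniformly in $\gamma\ge1$. We write $\varepsilon_R$ for quantities which tend to zero as $R\to\infty$ with $p$ and $G$ fixed. Thus $\varepsilon_R$ absorbs any factor depending on $p$ and $\gamma$. By (2.1),

$$|\nabla_y^i\partial_s^jH|\le\varepsilon_RR^{-i}\qquad(i+j\le2).\tag{2.3}$$

The mean value of $w$ over a set $S$ is denoted by $\langle w\rangle_S$, and $\|w\|_{1,2}^2=\int(|\nabla w|^2+w^2)$. Finally, $\Gamma$ is the fundamental solution of $-\Delta$.

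## 3. Auxiliary results

Let $\Omega'=\{y\in\Omega_R:d(y)>t'\}$ with $1\le t'\le C_N$. The value of $t'$ is fixed in Section 5. The sets $R^{-1}\Omega'$ are connected and uniformly of class $C^2$, so scale invariant inequalities hold on $\Omega'$ with constants independent of $R$.

Let $\mathcal V=H^1_0(\Omega';\mathbb R^N)$, with norm $\|\xi\|=\|\nabla\xi\|_2$ and dual norm $\|\cdot\|_*$. Its elements are extended by zero. For $e\in L^2(\Omega')$, set $\bar e=\langle e\rangle_{\Omega'}$ and define $Pe\in\mathcal V^*$ by

$$Pe(\xi)=\int_{\Omega'}e\operatorname{div}\xi .$$

The following is the inequality of Nečas (see [11, Section III.3]).

**Proposition 3.1.** *There is $C_\Omega$ such that $\|e-\bar e\|_2\le C_\Omega\|Pe\|_*$ for all $e\in L^2(\Omega')$.*

**Lemma 3.2.** *Suppose that $\mathcal B\in\mathcal V^*$ satisfies $|\mathcal B(\xi)|\le\sigma\|\nabla\xi\|_1$ for all $\xi$, and let $U\in\mathcal V$ be its Riesz representative. Then $\|\nabla U\|_4^2\le C\sigma\|\mathcal B\|_*$.*

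*Proof.* By the Hahn–Banach theorem, $\Delta U=\operatorname{div}S$ with $|S|\le\sigma$. The interior and boundary $W^{1,4}$ estimates give, for every ball $B\subset\mathbb R^N$,

$$\langle|\nabla U|^4\rangle_B^{1/4}\le C\langle|\nabla U|^2\rangle_{2B}^{1/2}+C\sigma .$$

Around almost every point of $\{|\nabla U|>\sigma\}$ there is a largest ball on which the mean of $|\nabla U|^2$ equals $\sigma^2$. Choose disjoint balls $B_j$ of this kind such that the balls $5B_j$ cover almost all of that set. Then

$$\int_{\{|\nabla U|>\sigma\}}|\nabla U|^4\le C\sigma^4\sum_j|B_j|\le C\sigma^2\|\nabla U\|_2^2 .$$

On the complement the same bound is immediate. $\square$

Let $m^*=2^*-1$ and

$$V_*=\Big(1+\frac{|y|^2}{N(N-2)}\Big)^{-\frac{N-2}2},\qquad Z_0=y\cdot\nabla V_*+\tfrac{N-2}2V_*,\qquad Z_j=\partial_jV_*\quad(1\le j\le N).$$

We recall the nondegeneracy of $V_*$ from [6].

**Proposition 3.3.** *The solutions in $D^{1,2}(\mathbb R^N)$ of $-\Delta\phi=m^*V_*^{m^*-1}\phi$ are the linear combinations of $Z_0,\dots,Z_N$.*

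Let $V$ be the radial solution of $-\Delta V=V_+^m$ with $V(0)=1$. Since $m<m^*$, it changes sign, and it is harmonic beyond its zero. The first estimate below goes back to [2].

**Lemma 3.4.** *We have $V\le V_*$, and $V$ tends to a limit $-\kappa<0$ at infinity. For $p$ near $2^*$ we have $0<V+\kappa\le C_N(1+|y|)^{2-N}$. As $p\to2^*$, $V\to V_*$ locally uniformly and $\kappa\to0$.*

*Proof.* Put $\rho=|y|$. While $V>0$, the function

$$\Xi=\rho^NV'^2+(N-2)\rho^{N-1}VV'+\tfrac{N-2}N\rho^NV^{p}$$

has derivative $(\frac{N-2}Np-2)\rho^NV^mV'\ge0$. Hence $\Xi\ge0$. The derivative of $-V'\rho^{-1}V^{-N/(N-2)}$ is a positive multiple of $\Xi$, so this quotient is at least its initial value $1/N$. Integration gives $V\le V_*$. The other assertions follow from continuous dependence, the identity $V+\kappa=\Gamma*V_+^m$ and dominated convergence. $\square$

## 4. The energy of a spike

For $b\in[\frac12,2]$, set

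$$\ell=\gamma^{-1/2}\kappa^{(m-1)/2},\qquad W_b(y)=\frac b\kappa V\big(b^{(m-1)/2}y/\ell\big),\qquad w_b=W_b+b.$$

Then $-\Delta W_b=\gamma(W_b)_+^m$ and $W_b\to-b$ at infinity. Define the charge $q$ and the radius $r$ by

$$q=\gamma\int(W_1)_+^m=\kappa^{-1}\ell^{N-2}\int V_+^m,\qquad q=Ar^N.$$

Since $(N-2)(m-1)/2\to2$, we have $r=o(1)$ and $\gamma\int(W_b)_+^m=q(1/b+o(1))$. In particular we may assume $r\le\delta$. Lemma 3.4 and the inequality $|y||\nabla w_b|\le(N-2)w_b$ give

$$\gamma\int w_b^m\le C_Nq,\qquad\gamma w_b^{m-1}\le\frac{C_N\ell^{-2}}{(1+|y|/\ell)^{3}},\qquad|\partial_bW_b|\le C_N(w_b+1).\tag{4.1}$$

Moreover $w_b\le C_Nq|y|^{2-N}$, so the set $\{w_b\ge\frac14\}$ lies in a ball of radius $o(r)$. Also $\ell=o(r)$.

Let $D=B_r(0)$, and let $\Gamma_D$ be its Green operator. Fix a nonzero radial function $0\le\chi_0\in C_c^\infty(B_1)$ and put $Y_j(y)=\ell^{-2}(\chi_0Z_j)(y/\ell)$. Note that $\|Y_j\|_1=o(q)$.

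**Proposition 4.1.** *There is $\delta_0=\delta_0(N)>0$ with the following property. Let $d(x)>1$ and $\|\varphi-1\|_{L^\infty(\partial D)}<\delta_0$. Then there are numbers $c_j$ and functions $u^0,u^1$ on $D$, with boundary values $\varphi$, such that*

$$-\Delta u^0=g_R(x+\cdot,u^0),\qquad-\Delta u^1=g_R(x+\cdot,u^1)-\sum_{j=1}^Nc_jY_j .$$

*They satisfy $|u^0-1|\le\frac12$ and $|u^1|\le3/\kappa$, and the matrix $\big(\int Y_j\partial_lu^1\big)_{j,l\ge1}$ is invertible. Put*

$$a_0(x,\varphi)=|\partial D|\,q^{-1}\,\partial_n(u^1-u^0).$$

*There is a $C^2$ function $E_0(x,\varphi)$ such that the following hold.*

*(a) $\partial_\varphi E_0[\dot\varphi]=q\langle a_0\dot\varphi\rangle_{\partial D}$, and $\partial_xE_0=-\int_D\big[\nabla_yH(x+\cdot,u^1)-\nabla_yH(x+\cdot,u^0)\big]$.*

*(b) The operator $\partial_\varphi a_0$ has norm at most $C_N$ on $L^\infty(\partial D)$ and on $L^2(\partial D)$. Moreover $r^{1/2}[a_0]_{C^{1/2}}\le C_N$, and $a_0(x,\lambda)=1/\lambda+o(1)$ for constant data $\lambda$.*

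*(c) The quantities $|E_0(x,1)|$, $|E_0(x,\varphi)-E_0(x',\varphi)|$, $R|\partial_xE_0|$, $R^2|\partial_x^2E_0|$ and $R\|\partial_xa_0\|_\infty$ are at most $\varepsilon_R$.*

*Proof.* Let $z$ be the harmonic extension of $\varphi$. The contraction principle gives $u^0=z+O(r^2)$.

We seek $u^1=-(W_b+\phi)$, where $\phi\in L^\infty(D)$ and $\int Y_j\phi=0$ for $0\le j\le N$. The equation for $(\phi,b,c)$ is

$$\begin{aligned}\phi-b&-\Gamma_D\Big[\gamma(W_b+\phi)_+^m-\gamma(W_b)_+^m+\sum_{j\ge1}c_jY_j\Big]\\&+\Big\{w_b(r)+\Gamma_D\big[(W_b+\phi)_-^m+H_s(x+\cdot,u^1)\big]\Big\}=-z.\end{aligned}\tag{4.2}$$

Near $(0,1,0)$, the term in braces and its first derivatives are $O(r^2)$. The derivative of the other terms at $(0,1,0)$ is

$$\mathcal L(\phi,b,c)=\phi-b-\Gamma_D\Big[\gamma m(W_1)_+^{m-1}\phi+\sum_{j\ge1}c_jY_j\Big].$$

*Step 1: $\mathcal L^{-1}$ has norm at most $C_N$.* Since $\mathcal L$ is Fredholm of index zero, it suffices to exclude a sequence $p\to2^*$ with unit vectors $(\phi,b,c)$ whose images tend to zero. In the variable $y/\ell$ the balls exhaust $\mathbb R^N$. By (4.1), the Green potentials are equicontinuous and bounded by $C_N(1+|y|)^{-1/2}$. Hence a subsequence converges uniformly to a nonzero solution of

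$$\phi-b=\Gamma*\Big[m^*V_*^{m^*-1}\phi+\sum_{l\ge1}c_l\chi_0Z_l\Big].$$

Multiply by $m^*V_*^{m^*-1}Z_j$, whose Newtonian potential is $Z_j$, and integrate. This gives

$$b\,m^*\!\int V_*^{m^*-1}Z_j+\sum_{l\ge1}c_l\int\chi_0Z_lZ_j=0 .$$

The first integral vanishes for $j\ge1$. It does not vanish for $j=0$, because $Z_0$ decays exactly like $|y|^{2-N}$. Thus $b=0$ and $c=0$. Iterating the integral equation shows that $\phi\in D^{1,2}$. Proposition 3.3 and the orthogonality conditions give $\phi=0$, a contradiction.

*Step 2: solution of (4.2).* Let $\|\phi\|_\infty+|b-1|\le\rho$, with $\rho$ small. In the variable $y/\ell$, the potential in the $\phi$-derivative of (4.2) differs from the one in $\mathcal L$ by at most

$$C_N\min\{\rho^{\min(1,m-1)},(1+|y|)^{-3}\}.$$

For the $b$-derivative we use (4.1) together with

$$\big|(W_b+\phi)_+^{m-1}-(W_b)_+^{m-1}\big|\,(w_b+1)\le C_N\rho^{\min(1,m-1)}w_b^{m-1}.$$

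So the derivative of the left side of (4.2) differs from $\mathcal L$ by at most $C_N\rho^{c_N}+o(1)$.

The inverse function theorem now gives $\delta_0$ and a solution which is $C^1$ in $(x,\varphi)$. Its $\varphi$-derivative is bounded by $C_N$ and its $x$-derivative by $\varepsilon_R/R$. For $\varphi=\lambda$ it equals $(0,\lambda,0)+o(1)$. The matrix in the statement is invertible because $-\kappa u^1(\ell\,\cdot)$ is uniformly close on $B_1$ to a dilate of $V_*$.

*Step 3: the energy.* Set

$$I(u)=\int_D\Big[\tfrac12|\nabla(u-z)|^2-G_0(u)-H(x+\cdot,u)\Big].$$

Let $E_0$ be $I(u^1)-I(u^0)$, minus the value of this difference for $H=0$ and $\varphi=1$. Since $\int Y_ju^1=0$ for $j\ge1$, differentiation gives (a). Assertion (c) follows from (2.3).

The function $\partial_n(u^1-u^0)$ is the integral of the Poisson kernel against $\Delta(u^1-u^0)$. We split this Laplacian into two parts.

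- The part $\gamma(W_b+\phi)_+^m+\sum c_jY_j$ is supported in a ball of radius $o(r)$. By (4.1), it and its $\varphi$-derivative have $L^1$ norm at most $C_Nq$. For $\varphi=\lambda$ its integral is $q(1/\lambda+o(1))$.
- The remaining part and its $\varphi$-derivative are bounded by $C_N$. For $\varphi=\lambda$ this part is $o(1)$ outside a ball of radius $o(r)$.

Since $r^N\le q$, this proves (b) except for the $L^2$ bound. By (a), the operator $\partial_\varphi a_0$ is symmetric. It is therefore also bounded in the $L^1$ norm, and the Riesz–Thorin theorem applies. $\square$

We now extend the energy to all $\varphi\in L^2(\partial D)$. Choose a smooth function $\tau$ with $\tau(s)=s$ for $|s-1|\le3\delta$, and with $|\tau-1|\le4\delta$, $0\le\tau'\le1$ and $|\tau''|\le C_N/\delta$. Put

$$E(x,\varphi)=E_0(x,\tau(\varphi))+q\langle\varphi-\tau(\varphi)\rangle_{\partial D}.$$

Then $\partial_\varphi E[\dot\varphi]=q\langle a\dot\varphi\rangle_{\partial D}$, where $a=1+\tau'(\varphi)\big(a_0(x,\tau(\varphi))-1\big)$. By (b), $|a_0(x,\tau(\varphi))-1|\le C_N\delta$. Hence there is $C_0=C_0(N)$, independent of $\delta$, such that

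$$|a-1|\le C_0\delta,\qquad\|a(x,\varphi)-a(x,\varphi')\|_s\le C_0\|\varphi-\varphi'\|_s\quad(s=2,\infty).\tag{4.3}$$

Assertion (c) remains true for $E$ and $a$.

For $v\in H^1_0(\Omega_R)$, we write $E(x,v)$ for the value at $\varphi=v(x+\cdot)|_{\partial D}$. The derivative $\partial_xE$ is always taken with $\varphi$ fixed.

## 5. The variational setting

For $\lambda$ near $1$, let $\theta_\lambda$ be the solution of $-\theta''=\theta^m$, $\theta(0)=0$, which increases to its maximum $\lambda$ at a point $t_\lambda$. We continue it by the constant $\lambda$ beyond $t_\lambda$. Thus $\theta_\lambda(t)=\lambda\theta_1(\lambda^{(m-1)/2}t)$, and $t_1\ge\pi/2$. Set

$$\Omega'=\{d>t_1+\eta\},\qquad\Omega''=\{d\ge t_1-\eta\},\qquad\mathcal H=\{h\in L^2(\Omega'):|h-1|\le\delta\}.$$

Let $\varsigma=\eta^3\gamma^{-1/(m-1)}$. Define $F(y,s)$ by $F(y,0)=0$ and $F_s(y,s)=g_0(s')$, where $s'$ is the point of $[-\varsigma,\ \theta_1(d(y))+\eta^3]$ nearest to $s$. Then $F$ does not depend on $y$ in $\Omega'$, and

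$$-\eta^3\le F_s\le\tfrac98,\qquad0\le F_{ss}\le m(\theta_1(d)+\eta^3)^{m-1}.$$

A *weighted configuration* $X$ is a finite family of points $x_i\in\Omega''$ with weights $\omega_i\in[0,1]$, such that the points of positive weight are at mutual distance at least $9r$. For $h\in\mathcal H$ and $v\in H^1_0(\Omega_R)$, define

$$J_{X,h}(v)=\int_{\Omega_R}\Big[\tfrac12|\nabla v|^2-F(y,v)-H(y,v)\Big]+\frac K2\int_{\Omega'}(v-h)^2+\sum_i\omega_iE(x_i,v).$$

By the trace inequality there is $C_1=C_1(N)$ such that

$$C_0q\langle\phi^2\rangle_{\partial D}\le C_1A\int_D(\phi^2+r^2|\nabla\phi|^2).\tag{5.1}$$

Put

$$Q=m(\theta_1(d)+\eta^3)^{m-1}+C_1A\,\mathbf 1_{\{d>t_1-2\eta\}}-K\mathbf 1_{\Omega'} .$$

**Lemma 5.1.** *If $\eta$ is small and $K$ is large, the following hold.*

*(a) If $w\in H^1_0(\Omega_R)$ is continuous and $-\Delta w\le Qw+\sigma$ in $\{w>0\}$, where $\sigma\ge0$ is a constant, then $w\le C\sigma$.*

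*(b) The functional $J=J_{X,h}$ has a unique minimizer $v$, and for every $w\in H^1_0(\Omega_R)$,*

$$c\|w-v\|_{1,2}^2\le J(w)-J(v)\le C\|J'(w)\|_{H^{-1}}^2.\tag{5.2}$$

*Proof.* The function $\theta_1'+\theta_1+\frac{m-1}2t\theta_1'$ is positive on $[0,t_1]$ and solves $-Z''=m\theta_1^{m-1}Z$ there. Regard $Q$ as a function of $t=d$. Let $\Psi$ solve $-\Psi''=(Q+2\eta)\Psi$ on $[0,t_1+\eta]$, with the same Cauchy data at $0$. For small $\eta$ it is positive, by continuous dependence.

Extend $\Psi$, independently of $K$, to a positive $W^{2,\infty}$ function which is constant for $t\ge t_1+1$. For large $K$ we have $-\Psi''\ge(Q+2\eta)\Psi$ everywhere. Since $|\Delta d|\le C/R$ where $d\le t_1+1$,

$$-\Delta\Psi(d)\ge(Q+\eta)\Psi(d),\qquad c\le\Psi\le C .$$

It follows that $\int(|\nabla\phi|^2-Q\phi^2)\ge\eta\|\phi\|_2^2$ on $H^1_0(\Omega_R)$. As $Q$ is bounded,

$$\int(|\nabla\phi|^2-Q\phi^2)\ge c\|\phi\|_{1,2}^2 .$$

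To prove (a), test with $(w-C\sigma\Psi(d))_+$. For (b), use (2.3), (4.3) and (5.1) to get

$$\big(J'(w+\phi)-J'(w)\big)\phi\ge\int(|\nabla\phi|^2-Q\phi^2)-Cr^2\|\phi\|_{1,2}^2\ge c\|\phi\|_{1,2}^2.\qquad\square$$

Enlarging $K$, we also require that $K\ge\eta^{-3}$ and that

$$|t_\lambda-t_1|\le\eta/2,\qquad\theta_\lambda\le\theta_1+\eta^3/2\qquad\text{whenever }|\lambda-1|\le4/K.\tag{5.3}$$

We call the minimizer $v$ the *field* of $(X,h)$, and we set $\mathcal F(X,h)=J_{X,h}(v)$. The field solves

$$-\Delta v=F_s(y,v)+H_s(y,v)-K\mathbf 1_{\Omega'}(v-h)-\sum_i\omega_i\mu_i.\tag{5.4}$$

Here $\mu_i$ is the positive measure on $\partial B_r(x_i)$ with surface density $q\,a(x_i,v)/|\partial D|$.

**Lemma 5.2.** *Every field splits as $v=v^\sharp+v^\flat$, where*

$$|v^\sharp|+|\nabla v^\sharp|+|\Delta v^\sharp|\le C,\qquad|v^\flat|+r|\nabla v^\flat|\le Cr^2 .$$

*In particular, there is a constant $C_2$ such that $|E(x,v)|\le C_2q$ for all fields $v$ and all $x\in\Omega''$.*

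*Proof.* Let $\zeta_r$ be a radial mollifier supported in $D$, and put

$$v^\flat=-\sum_i\omega_i\,\Gamma*(\mu_i-\zeta_r*\mu_i).$$

The summands are supported in the disjoint balls $B_{2r}(x_i)$. Since $a$ is bounded, $|v^\flat|+r^{1/2}[v^\flat]_{C^{1/2}}\le Cr^2$.

Now $-\Delta v^\sharp+K\mathbf 1_{\Omega'}v^\sharp=O(1)$. Lemma 5.1(a) bounds $\pm v^\sharp$. This bounds $\Delta v^\sharp$, and elliptic estimates bound $\nabla v^\sharp$.

It follows from these bounds and Proposition 4.1(b) that $r^{1/2}[a(x_i,v)]_{C^{1/2}}\le C$. The gradient estimate for single layer potentials with Hölder density gives $|\nabla v^\flat|\le Cr$. $\square$

## 6. Almost maximal configurations

In this section $h\in\mathcal H$ is fixed. Let $k$ be the integer part of $|\Omega'|/q$.

A configuration is *separated* if all its weights equal $1$ and its points are at mutual distance at least $10r$. A separated configuration of $k$ points is *almost maximal* if moving one point, in such a way that the configuration stays separated, never increases $\mathcal F$ by more than $qr^2$.

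**Lemma 6.1.** *Let $X^0$ be separated, with field $v^0$. Let $X^1=X^0\cup\{x\}$ also be separated, with field $v^1$. Then $\|v^1-v^0\|_\infty\le Cr^2$, and*

$$\mathcal F(X^1,h)-\mathcal F(X^0,h)=E(x,v^0)-\tfrac12q^2\Gamma(r)+O(\delta qr^2).$$

*Proof.* Let $v^\omega$ be the field obtained by giving $x$ the weight $\omega$, and put $\phi=v^\omega-v^0$. The Sobolev and trace inequalities bound the mean of $|\psi|$ over any ball or sphere of radius $\rho$ by $C\rho^{1-N/2}\|\nabla\psi\|_2$. So (5.2) gives $\|\phi\|_{1,2}\le Cr^{N/2+1}$, and the mean of $|\phi|$ over every ball of radius $r$ is $O(r^2)$. Lemma 5.2 and the mean value inequality give $|\phi|\le Cr^2$.

Take $\rho=\sqrt r$, and test the difference of the two equations (5.4) with

$$\psi=\big(\min\{\Gamma(|\cdot-x|),\Gamma(r)\}-\Gamma(\rho)\big)_+.$$

The left side is

$$\langle\phi\rangle_{\partial B_r(x)}-\langle\phi\rangle_{\partial B_\rho(x)}=\langle\phi\rangle_{\partial B_r(x)}+o(1)r^2 .$$

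The volume terms contribute $O(r^2\rho^2)$, and by (4.3) so do the points of $X^0$. Hence

$$\langle\phi\rangle_{\partial B_r(x)}=-\omega q\Gamma(r)+O(\delta r^2).$$

The derivative of $\mathcal F$ with respect to $\omega$ is therefore

$$E(x,v^\omega)=E(x,v^0)-\omega q^2\Gamma(r)+O(\delta qr^2).$$

Integrating over $\omega\in[0,1]$ completes the proof. $\square$

**Theorem 6.2.** *Let $X$ be almost maximal, with field $v$. Set $\lambda=\max v$ and $e=(v-h)|_{\Omega'}$. Then:*

*(a) the points $x_i$ are interior to $\Omega''$, and their mutual distances exceed $12r$; moreover $\lambda-v\le Cr^2$ in every ball $B_{2r}(x_i)$;*

*(b) $|\lambda-1|\le2\delta$, and $\lambda-v+r|\nabla v|\le Cr^2$ in $\Omega'$; moreover $-\varsigma<v<\theta_1(d)+\eta^3$ in $\overline{\Omega_R}$;*

*(c) $|v-2\bar e-1|\le\delta$ in $\Omega'$.*

*Proof.* *Step 1: the total charge and the maximum of the field.* In this step and the next, $v$ may be the field of any separated configuration of $k$ or $k-1$ points. Testing (5.4) with $\min\{d,1\}$ gives

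$$K\bar e=\langle F_s(v)\rangle_{\Omega'}-\frac1k\sum_i\langle a(x_i,v)\rangle_{\partial D}+O(\varepsilon_R).\tag{6.1}$$

Thus $K\bar e\ge-2$. Since $K\delta\le1$, we obtain

$$\lambda\ge1-3/K,\qquad K(\lambda-h)\ge-4.\tag{6.2}$$

In $\{d<t_1\}$ we have $-\Delta(v-\theta_1(d))\le C_N\eta^3$, so that $v\le\theta_1(d)+(\lambda-1)_++C_N\eta^3$ there. Since $\theta_1(t_1-\eta)\le1-\eta^2/4$, for small $\eta$ this yields

$$v\le\lambda-\eta^2/8\qquad\text{in }\{d\le t_1-\eta\}.\tag{6.3}$$

*Step 2: each spike lowers the field nearby.* Put $\psi=\lambda-v\ge0$. By (5.4) and (6.2), on every ball where $\psi\le1/K$ we have

$$-\Delta\psi\ge\sum_j\mu_j-7.$$

If $B_{26r}(x_j)$ is such a ball, its Green function gives $\psi\ge(c_NA-C_N)r^2$ on the closed ball of radius $13r$ about $x_j$. If it is not, the same bound follows from $|\nabla v|\le C$. We fix $A$ so large that $A>|B_{10}|$ and

$$\psi>4r^2\qquad\text{on }\overline{B_{13r}(x_j)}\text{ for every }j.\tag{6.4}$$

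Let $x_*$ be a maximum point of $v$. By (6.3) and (6.4), adding $x_*$ gives a separated configuration. Since $\psi(x_*)=0$ and $\Delta\psi\le7$ in $B_r(x_*)$,

$$\langle\psi\rangle_{\partial B_r(x_*)}\le2r^2.\tag{6.5}$$

*Step 3: proof of (a).* Remove $x_i$ from $X$. Let $v^0$ be the resulting field, let $\lambda^0$ be its maximum, and put $\psi^0=\lambda^0-v^0\ge0$. By (4.3),

$$E(x,v^0)=E(x,\lambda^0)-(1+O(\delta))\,q\,\langle\psi^0\rangle_{\partial B_r(x)}.$$

The first term on the right is independent of $x$ up to $\varepsilon_R$. We compare the position $x_i$ with a maximum point of $v^0$. Almost maximality, Lemma 6.1 and (6.5) give

$$\langle\psi^0\rangle_{\partial B_r(x_i)}\le(3+C\delta)r^2\le4r^2.$$

By (6.4), $|x_i-x_j|>12r$ for $j\ne i$.

From now on $v$ is the field of $X$. Lemma 6.1 gives $\langle\lambda-v\rangle_{\partial B_r(x_i)}\le Cr^2$. The function $\lambda+Cr^2-v^\sharp$ is nonnegative and has bounded Laplacian, so Harnack's inequality gives $\lambda-v\le Cr^2$ in $B_{2r}(x_i)$. By (6.3), $x_i$ is interior to $\Omega''$.

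*Step 4: proof of (b).* With $C$ as in (a), set

$$\lambda'=\min\Big\{\lambda-Cr^2,\ 1+\frac1{2K}\Big\},\qquad\underline v=\theta_{\lambda'}(d).$$

Then

$$-\Delta\underline v\le F_s(y,\underline v)-K\mathbf 1_{\Omega'}(\underline v-h)+\varepsilon_R.$$

For $d<t_{\lambda'}$ this follows from (5.3). For $d>t_{\lambda'}$ it follows from $(\lambda')^m\ge\frac34\ge K(\lambda'-h)$.

By (a), the measures $\mu_i$ vanish on $\{v<\underline v\}$. Lemma 5.1(a) therefore gives $v\ge\underline v-\varepsilon_R$.

If $\lambda'=1+\frac1{2K}$, the left side of (6.1) is at least $\frac12-K\delta-\varepsilon_R$, while the right side is at most $\frac18+C_0\delta+\varepsilon_R$. This is impossible. Hence $\lambda'=\lambda-Cr^2$ and $|\lambda-1|\le3/K$.

The set $\{v>\theta_\lambda(d)\}$ is contained in $\{d<t_\lambda\}$, and $\mu_i\ge0$. A second application of Lemma 5.1(a) gives

$$\theta_{\lambda-Cr^2}(d)-\varepsilon_R\le v\le\theta_\lambda(d)+\varepsilon_R.$$

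Together with (5.3), this proves the bounds on $v$ in (b). The gradient bound follows from Lemma 5.2 and the interior estimate for $v^\sharp-\lambda$ on balls of radius $r$.

Now (6.1) reads $K(\lambda-\bar h)=\lambda^m-1$, up to an error at most $C_0\delta+o(1)$. For $K$ large in terms of $C_0$, this forces $|\lambda-1|\le2\delta$.

*Step 5: proof of (c).* By (a), (b) and Proposition 4.1(b), we have $a(x_i,v)=1/\lambda+o(1)$. So (6.1) becomes

$$K\bar e=\lambda^m-\lambda^{-1}+o(1)=\sigma(\lambda-1)+o(1)$$

for some $\sigma\in[1,7]$. Since $\bar e=\lambda-\bar h+o(1)$, in $\Omega'$ we obtain

$$v-2\bar e-1=\frac{K-2\sigma}{K-\sigma}(\bar h-1)+o(1).$$

The modulus of the right side is at most $(1-1/K)\delta+o(1)\le\delta$. $\square$

## 7. The Pohozaev defect

From now on $X$ ranges over the compact set $(\Omega'')^k$, and its weights are determined by its points. Let $\rho_i=\min_{j\ne i}|x_i-x_j|$, and put

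$$\omega_i=\omega(\rho_i/r),\qquad\Theta(X)=4C_2\,q\sum_i\vartheta(\rho_i/r)^2.$$

Here $\omega$ is $0$ on $[0,9]$ and $1$ on $[10,\infty)$, while $\vartheta$ is $1$ on $[0,10]$ and $0$ on $[11,\infty)$. Both functions are continuous, and affine in between. Thus crowded points are switched off, and $\Theta$ will penalize them.

We next modify vector fields so that they are constant near the spikes. Let $\beta(x)$ be the continuous piecewise affine function of $\operatorname{dist}(x,\mathbb R^N\setminus\Omega')/r$ which is $0$ on $[0,5]$ and $1$ on $[6,\infty)$. Let $\chi_i$ be the translate to $x_i$ of a standard cutoff which equals $1$ on $B_{2r}$ and is supported in $B_{3r}$. For $\xi\in\mathcal V$, set

$$\xi_i=\beta(x_i)\langle\xi\rangle_{B_r(x_i)},\qquad\xi^X=\xi+\sum_i\omega_i\chi_i(\xi_i-\xi)\in\mathcal V,$$

$$\nu_i(\xi)=\langle|\nabla\xi|^2\rangle_{B_{20r}(x_i)}^{1/2}.$$

Poincaré's inequality gives $\|\xi\|_2\le CR\|\xi\|$ and

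$$\begin{gathered}\langle|\xi-\xi_i|^2\rangle^{1/2}_{B_{4r}(x_i)}\le Cr\nu_i(\xi),\qquad|\xi_i-\xi_j|\le Cr\nu_i(\xi)\ \text{ if }|x_i-x_j|\le12r,\\ \sum_{\rho_i\ge8r}r^N\big(\nu_i(\xi)^2+R^{-2}|\xi_i|^2\big)\le C\|\xi\|^2.\end{gathered}\tag{7.1}$$

Near $\partial\Omega'$ we use here that $\xi$ vanishes on a fixed fraction of $B_{20r}(x_i)$. In particular, $|\langle\xi\rangle_{B_r(x_i)}|\le Cr\nu_i(\xi)$ if $x_i$ is within distance $6r$ of the complement of $\Omega'$. The analogous $L^1$ inequalities also hold.

In $\Omega'$, the nonlinear part of the stress tensor is

$$T_0(s,z)=z\otimes z+\big(F(s)-F(1)-(s-1)-\tfrac12|z|^2\big)\mathrm{Id}.$$

It vanishes to second order at $(1,0)$. Multiplying it by a cutoff, we obtain a function $T$ such that

$$T=T_0\ \text{ if }|s-1|+|z|\le3\delta,\qquad|T|\le C\delta^2,\qquad|DT|\le C\delta.$$

Given $v\in H^1_0(\Omega_R)$, define

$$\mathcal I(\zeta)=\int_{\Omega'}\Big[(v+H(y,v))\operatorname{div}\zeta+T(v,\nabla v):\nabla\zeta+\nabla_yH(y,v)\cdot\zeta\Big],$$

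and let $\mathcal I_0$ be the same expression with $T_0$ in place of $T$. Put

$$\mathcal S_{X,v}(\xi)=\mathcal I(\xi^X)-\int_{\Omega'}v\operatorname{div}\xi-\sum_i\omega_i\,\partial_xE(x_i,v)\cdot\xi_i.$$

The two terms which are linear in $v$ add up to $-\int\nabla v\cdot(\xi^X-\xi)$.

**Definition 7.1.** The *Pohozaev defect* of $(X,h)$ is

$$\mathcal B_{X,h}=Ph+\mathcal S_{X,v}\in\mathcal V^*,$$

where $v$ is the field of $(X,h)$.

**Lemma 7.2.** *The following estimates hold.*

*(a) $|\mathcal B_{X,h}(\xi)|\le C\delta\|\nabla\xi\|_1$.*

*(b) $\|\mathcal S_{X,w}-\mathcal S_{X,w'}\|_*\le C\delta\|w-w'\|_{1,2}$.*

*(c) Let $X'$ be almost maximal for $h$, with field $v'$. Let $n$ be the number of indices for which $x_i\ne x_i'$ or $\omega_i(X)<1$. Then $\|\mathcal S_{X,v'}-\mathcal S_{X',v'}\|_*^2\le Cr^4qn$.*

*Proof.* Assertions (a) and (b) follow term by term from $Ph=P(h-1)$, the bounds on $T$, (2.3), Proposition 4.1(c), (7.1) and $r\le\delta$. Whenever $\xi$ occurs undifferentiated, other than in $\xi^X-\xi$, it is accompanied by a factor $\varepsilon_R/R$.

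For (c), note that $\xi^X-\xi^{X'}$ is a sum of at most $2n$ terms $\pm\omega_i\chi_i(\xi_i-\xi)$. Each of them has compact support, so we may subtract the constant $T(\lambda,0)$ from $T$. By Theorem 6.2(b),

$$|T(v',\nabla v')-T(\lambda,0)|+r|\nabla v'|\le Cr^2\qquad\text{in }\Omega'.$$

Each term therefore contributes at most $Cr^{N+2}\big(\nu_i(\xi)+|\xi_i|/R\big)$, including its $\partial_xE$ part. The Cauchy–Schwarz inequality and (7.1) complete the proof. $\square$

**Proposition 7.3.** *Let $v$ be the field of $(X,h)$, and put $e=(v-h)|_{\Omega'}$, $\mathcal B=\mathcal B_{X,h}$ and $\Theta=\Theta(X)$. For every $\xi\in C_c^\infty(\Omega';\mathbb R^N)$ with $\|\xi\|=1$, there is a family $(X_t,h_t)\in(\Omega'')^k\times\mathcal H$ such that, up to terms $o(t)$ as $t\to0^+$,*

*(a) $|\Theta(X_t)-\Theta|\le Ct\sqrt\Theta$;*

*(b) $\big|\mathcal F(X_t,h_t)-\mathcal F(X,h)+t(\mathcal B+Pe)(\xi)\big|\le Ct\big(\sqrt\Theta+\|(T_0-T)(v,\nabla v)\|_{L^2(\Omega')}+\|e^2\|_2+r\|e\|_2\big)$;*

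*(c) $\|\mathcal B_{X_t,h_t}\|_*^2\le\|\mathcal B\|_*^2+Ct\delta\|\mathcal B\|_*$.*

*Proof.* All parameters are fixed as $t\to0$, and we omit the terms $o(t)$.

Let $\hat\chi_i$ be a standard cutoff which equals $1$ on $B_{3r}(x_i)$ and is supported in $B_{4r}(x_i)$. Define

$$\hat\xi=\xi+\sum_{\rho_i\ge8r}\hat\chi_i(\xi_i-\xi),\qquad\Pi_t=\mathrm{id}+t\hat\xi,$$

$$h_t=h\circ\Pi_t^{-1},\qquad X_t=(x_i+t\xi_i)_i.$$

Then $\|\hat\xi\|\le C$. The map $\Pi_t$ preserves $\Omega'$, and it translates $B_{3r}(x_i)$ by $t\xi_i$ whenever $\rho_i\ge8r$. For small $t$, the other points keep $\omega=0$ and $\vartheta=1$.

By (7.1), a distance $\rho_i<12r$ changes by at most $Ctr\nu_i(\xi)$. So $\omega_i$ and $\vartheta(\rho_i/r)$ change by at most $Ct\nu_i(\xi)$. The Cauchy–Schwarz inequality gives (a).

Consider the functional $\hat J_t(w)=J_{X_t,h_t}(w\circ\Pi_t^{-1})$, and let $\hat v_t$ be its minimizer. After the change of variables, the coefficients of the volume integrals differ from those at $t=0$ by $O(t|\nabla\hat\xi|)$, and $H$ is evaluated at $\Pi_t(y)$. In the terms $E$ the traces are unchanged; only the centres and the weights vary. Since $v$ and $\nabla v$ are bounded, (2.3), Proposition 4.1(c) and (7.1) give $\|\hat J_t'(v)\|_{H^{-1}}\le Ct$. By (5.2),

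$$\|\hat v_t-v\|_{1,2}\le Ct,\qquad\mathcal F(X_t,h_t)=\hat J_t(v)+O(t^2).\tag{7.2}$$

Direct differentiation gives

$$\begin{aligned}\hat J_t(v)-\hat J_0(v)={}&-t\,\mathcal I_0(\hat\xi)+t\sum_i\omega_i\,\partial_xE(x_i,v)\cdot\xi_i+\frac{Kt}2\int_{\Omega'}e^2\operatorname{div}\hat\xi\\&+\sum_i\big(\omega_i(X_t)-\omega_i\big)E(x_i,v).\end{aligned}$$

Only indices with $\rho_i\le10r$ occur in the last sum, so this sum is $O(t\sqrt\Theta)$.

It remains to compare $\mathcal I_0(\hat\xi)$ with $\mathcal I(\xi^X)$. The difference $\hat\xi-\xi^X$ is the sum of the fields $\zeta_i=(\hat\chi_i-\omega_i\chi_i)(\xi_i-\xi)$, over $\rho_i\ge8r$. Those with $\omega_i<1$ contribute $O(\sqrt\Theta)$ to $\mathcal I_0$.

If $\omega_i=1$, then $\zeta_i$ is supported away from the measures in (5.4). Multiplying that equation by $\zeta_i\cdot\nabla v$ gives

$$\mathcal I_0(\zeta_i)=-K\int e\,\zeta_i\cdot\nabla v.$$

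The sum of these terms is $O(r\|e\|_2)$. Finally,

$$|\mathcal I_0(\xi^X)-\mathcal I(\xi^X)|\le C\|(T_0-T)(v,\nabla v)\|_{L^2(\Omega')}.$$

This proves (b).

For (c), put $\hat{\mathcal B}_t(U)=\mathcal B_{X_t,h_t}(U\circ\Pi_t^{-1})$ for $U\in\mathcal V$. We claim that

$$\|\hat{\mathcal B}_t-\mathcal B\|_*\le C\delta t.\tag{7.3}$$

Since $\Pi_t$ is a translation on the support of each relevant $\chi_i$, we have

$$(U\circ\Pi_t^{-1})^{X_t}\circ\Pi_t=U+\sum_i\omega_i(X_t)\,\chi_i\big(\beta(x_i+t\xi_i)\langle U\rangle_{B_r(x_i)}-U\big).$$

The difference $\hat{\mathcal B}_t(U)-\mathcal B(U)$ has four sources.

- The change of variables produces factors $O(t|\nabla\hat\xi|)$. They multiply $(h-1)\nabla U$, $T\nabla U^X$ or the terms containing $H$. No such factor occurs in $\int\nabla v\cdot(U^X-U)$.
- The field $v$ is replaced by $\hat v_t$. This is controlled by Lemma 7.2(b) and (7.2).
- The numbers $\omega_i$ and $\beta(x_i)$ vary. By (7.1) and the sentences following it, this contributes at most $C\delta t\sum_{\rho_i\ge8r}r^N\nu_i(\xi)\big(\nu_i(U)+|U_i|/R\big)$.
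- The space arguments of $H$, $\nabla_yH$ and $\partial_xE$ move. This contributes at most $t\varepsilon_R\|U\|$, by (2.3), Proposition 4.1(c) and Poincaré's inequality.

Each contribution is $O(\delta t\|U\|)$, which proves (7.3).

Now

$$\|\mathcal B_{X_t,h_t}\|_*^2=\max_{U\in\mathcal V}\Big[2\hat{\mathcal B}_t(U)-\|U\circ\Pi_t^{-1}\|^2\Big].$$

As $t\to0$, the maximizers converge in $\mathcal V$ to the Riesz representative $U_0$ of $\mathcal B$. Hence

$$\|\mathcal B_{X_t,h_t}\|_*^2-\|\mathcal B\|_*^2\le C\delta t\|\mathcal B\|_*+Ct\int|\nabla\hat\xi||\nabla U_0|^2.$$

By Lemmas 3.2 and 7.2(a), the last integral is at most $C\|\nabla U_0\|_4^2\le C\delta\|\mathcal B\|_*$. $\square$

## 8. Proofs of Theorems 2.1, 1.1 and 1.2

Let $M=2KC_\Omega^2+1$. On $(\Omega'')^k\times\mathcal H$, define

$$\Phi(X,h)=\mathcal F(X,h)-\Theta(X)-\frac M2\|\mathcal B_{X,h}\|_*^2.$$

**Proposition 8.1.** *The functional $\Phi$ attains its maximum.*

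*Proof.* Take a maximizing sequence with $X^n\to X$ and $h_n\rightharpoonup h$ in $L^2$. Let $v$ be the field of $(X,h)$. By the compactness of the embedding and of the trace operators, $J_{X^n,h_n}'(v)\to0$ in $H^{-1}$. By (5.2), the fields $v_n$ converge strongly to $v$. Hence $\mathcal S_{X^n,v_n}\to\mathcal S_{X,v}$ in $\mathcal V^*$.

Up to terms which tend to zero as $n\to\infty$, we therefore have

$$\Phi(X^n,h_n)-\Phi(X,h)=\frac K2\|h_n-h\|_2^2-\frac M2\|P(h_n-h)\|_*^2.$$

The mean of $h_n-h$ tends to zero. By Proposition 3.1, the upper limit of the right side is nonpositive. $\square$

**Theorem 8.2.** *Let $(X,h)$ be a maximum point of $\Phi$, with field $v$. Then $X$ is almost maximal, $v=h$ in $\Omega'$, and $\mathcal B_{X,h}=0$.*

*Proof.* Write $\mathcal B=\mathcal B_{X,h}$, $\Theta=\Theta(X)$ and $e=(v-h)|_{\Omega'}$. Set

$$\Sigma=\|e\|_2+\|\mathcal B\|_*.$$

We use three kinds of competitors.

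*Step 1: relocation of points.* Let $n_0$ be the number of indices with $\rho_i<10r$, so that $\Theta\ge4C_2qn_0$. Since $k|B_{10r}|<|\Omega'|$, we can move these $n_0$ points one after another to obtain a separated configuration $\tilde X$. Evaluating $J_{X,h}$ at the field of $(\tilde X,h)$ gives

$$\mathcal F(X,h)\le\mathcal F(\tilde X,h)+2C_2qn_0.$$

Let $X'$ maximize the upper semicontinuous function

$$\mathcal F(X',h)-qr^2\,\#\{i:x_i'\ne\tilde x_i\}$$

over all separated configurations of $k$ points. Then $X'$ is almost maximal, and $\Theta(X')=0$ by Theorem 6.2(a). Let $v'$ be its field, and put $n_1=\#\{i:x_i'\ne\tilde x_i\}$. The gain

$$\mathcal G=\mathcal F(X',h)-\mathcal F(X,h)+\Theta$$

satisfies $\mathcal G\ge qr^2n_1+\Theta/2$.

By Theorem 6.2(a), (4.3) and Proposition 4.1(c), we have $E(x,v')\le E(x_i',v')+Cqr^2$ for every $x\in\Omega''$ and every $i$. So (5.2) gives

$$c\|v-v'\|_{1,2}^2\le J_{X,h}(v')-\mathcal F(X,h)\le Cqr^2n_1+2C_2qn_0+\mathcal G\le C\mathcal G.$$

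Define $\mathcal D\ge0$ by

$$\mathcal D^2=\|v-v'\|_{1,2}^2+\Theta+qr^2n_1.$$

We have shown that $\mathcal D^2\le C\mathcal G$. Lemma 7.2(b),(c) gives $\|\mathcal B_{X',h}-\mathcal B\|_*\le C\delta\mathcal D$. Since $\Phi(X',h)\le\Phi(X,h)$,

$$\mathcal G\le\frac M2\big(\|\mathcal B_{X',h}\|_*^2-\|\mathcal B\|_*^2\big)\le C\delta\mathcal D\big(\|\mathcal B\|_*+\delta\mathcal D\big).$$

For small $\delta$ we conclude that

$$\mathcal D\le C\delta\Sigma.\tag{8.1}$$

*Step 2: inner variations.* The function $T_0-T$ is Lipschitz on bounded sets. By Theorem 6.2(b), it vanishes at $(v',\nabla v')$ in $\Omega'$. Thus

$$\|(T_0-T)(v,\nabla v)\|_{L^2(\Omega')}\le C\mathcal D.$$

Also $|e|\le C$ and $|e|\le|v-v'|+4\delta$, so that

$$\|e^2\|_2\le C\mathcal D+4\delta\|e\|_2.$$

We apply Proposition 7.3 to $\xi$ and to $-\xi$, and use $\Phi(X_t,h_t)\le\Phi(X,h)$ together with (8.1). By density,

$$\|\mathcal B+Pe\|_*\le C\delta\Sigma.\tag{8.2}$$

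Proposition 3.1 then yields

$$\|e-\bar e\|_2\le C_\Omega\|\mathcal B\|_*+C\delta\Sigma.\tag{8.3}$$

*Step 3: variation of $h$.* Let $\tilde h$ be the pointwise projection of $v-2\bar e$ onto $[1-\delta,1+\delta]$, and put $\dot h=\tilde h-h$. By Theorem 6.2(c), the function $v'-2\langle v'-h\rangle_{\Omega'}$ takes its values in this interval. Hence, with all norms taken on $\Omega'$,

$$\|\dot h-(e-2\bar e)\|_2\le3\|v-v'\|_2\le C\delta\Sigma.$$

Since $P$ vanishes on constants, this and (8.2) give

$$\|P\dot h+\mathcal B\|_*\le C\delta\Sigma,\qquad\int_{\Omega'}e\dot h=\|e-\bar e\|_2^2-\|\bar e\|_2^2+O(\delta\Sigma^2).$$

The segment $h+t\dot h$, $0\le t\le1$, lies in $\mathcal H$. By (5.2), the field changes along it by at most $Ct\|\dot h\|_2$ in $H^1$, and the derivative of $\mathcal F$ at $t=0$ is $-K\int e\dot h$. Maximality and Lemma 7.2(b) give

$$-K\int_{\Omega'}e\dot h-M(\mathcal B,P\dot h)_*\le C\delta\Sigma^2 .$$

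Therefore

$$M\|\mathcal B\|_*^2+K\|\bar e\|_2^2\le K\|e-\bar e\|_2^2+C\delta\Sigma^2.$$

By (8.3) and the choice of $M$, it follows that $\|\mathcal B\|_*^2+\|\bar e\|_2^2\le C\delta\Sigma^2$. Using (8.3) once more, we get $\Sigma^2\le C\delta\Sigma^2$.

For small $\delta$ this forces $\Sigma=0$. Then $\mathcal D=0$ by (8.1), so $n_0=n_1=0$ and $X=X'$. $\square$

*Proof of Theorem 2.1.* The requirements made so far on $\delta$ and $p$ depend only on $N$ and $\Omega$. They determine $p_\Omega$. Fix $p\in(p_\Omega,2^*)$, let $R$ be large, and let $(X,h)$ and $v$ be as in Theorem 8.2.

By Theorem 6.2, all the weights equal $1$, and the truncations in $F$ and $E$ are inactive. Since $v=h$ in $\Omega'$, equation (5.4) becomes

$$-\Delta v=g_R(y,v)-\sum_i\mu_i.$$

Let $u_i^0,u_i^1,c_{ij}$ be given by Proposition 4.1 in $B_r(x_i)$, with the trace of $v$ as boundary datum. By uniqueness in the contraction principle, $v=u_i^0$ in this ball. Define $u=u_i^1$ in each $B_r(x_i)$, and $u=v$ elsewhere. The density of $\mu_i$ is $\partial_n(u_i^1-u_i^0)$, so the surface terms cancel and

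$$-\Delta u=g_R(y,u)-\sum_{i,j}c_{ij}Y_j(\cdot-x_i).\tag{8.4}$$

It remains to prove that $c_{ij}=0$. In this argument the constants may depend on all the parameters.

Fix $i$ and $\mathbf e\in\mathbb R^N$. Let $X_t$ be obtained by moving $x_i$ to $x_i+t\mathbf e$, and keep $h$ fixed. By Theorem 6.2(a), $X_t$ is admissible and $\Theta(X_t)=0$ for small $|t|$. Put $\zeta=\hat\chi_i\mathbf e$ and $\Pi_t=\mathrm{id}+t\zeta$. As in (7.2), the field $v_t$ of $(X_t,h)$ satisfies

$$\|v_t-v\circ\Pi_t^{-1}\|_{1,2}=O(t),\qquad\mathcal F(X_t,h)=J_{X_t,h}(v\circ\Pi_t^{-1})+O(t^2).$$

Since $v$ is of class $H^2$ away from the spheres, $v_t-v$ is $O(t)$ in $L^2(\Omega_R)$ and in $H^1(\Omega_R\setminus B_{3r/2}(x_i))$. The operator $\xi\mapsto\xi^{X_t}$ varies by $O(t)$ in norm, and $\nabla\xi^{X_t}=0$ on $B_{3r/2}(x_i)$. Hence $\|\mathcal B_{X_t,h}\|_*=O(t)$.

Maximality of $\Phi$ now implies

$$\frac{d}{dt}\Big|_{t=0}J_{X_t,h}(v\circ\Pi_t^{-1})=0.$$

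The term containing $K$ contributes nothing to this derivative, because $v=h$. Moreover, $u=v$ wherever $\nabla\zeta\ne0$. By the formula for $\partial_xE_0$ in Proposition 4.1(a), the derivative is the inner variation at $u$, along $\zeta$, of

$$\int_{\Omega_R}\Big[\tfrac12|\nabla u|^2-G_0(u)-H(y,u)\Big].$$

By (8.4), this inner variation equals

$$\sum_jc_{ij}\int Y_j(\cdot-x_i)\,\mathbf e\cdot\nabla u.$$

Since $\mathbf e$ is arbitrary and the matrix in Proposition 4.1 is invertible, $c_{ij}=0$. Thus $u$ solves (2.2).

Finally, $u\ge\frac12$ in $\Omega'$ outside the balls $B_r(x_i)$, whose total volume is at most $10^{-N}|\Omega'|$. Hence $\int u_+^p\ge cR^N$. With $t=R^{2/(p-2)}$, the function $u_R(x)=t\,u(Rx)$ solves $(P)$ and satisfies $\|u_R\|_p\ge ct$. Testing (2.2) with $u$ gives

$$f(u_R)=t^pR^{-N}\int_{\Omega_R}\Big[\Big(\frac p2-1\Big)G_0(u)+\frac12uH_s-H\Big]\ge ct^p.$$

Letting $R\to\infty$ completes the proof. $\square$

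*Proof of Theorem 1.1.* Let $\psi\in C^{2,\alpha}(\overline\Omega)$ solve $-\Delta\psi=\Lambda$, with $\psi=u_0$ on $\partial\Omega$. Then $u$ solves $(P_1)$ if and only if $u-\psi$ solves $(P)$ with $G(x,s)=|s+\psi(x)|^p/p$. We have

$$t^{-p}G(x,ts)=\frac1p\,\big|s+\psi(x)/t\big|^p.$$

Since $p>2$, condition (2.1) holds with $\gamma_\pm=1$. Theorem 2.1 gives bounded solutions whose $L^p$ norms, and hence whose $H^1$ norms, tend to infinity. They are classical by elliptic regularity. $\square$

*Proof of Theorem 1.2.* The function $s\mapsto\int_0^s\arctan(\sigma^2)\,d\sigma$ has bounded first and second derivatives. Therefore (2.1) holds, and Theorem 2.1 applies. $\square$
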